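\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\C{{\bf C}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\Poly{\mathcal{P}}
\newcommand\U{\mathcal{U}}
\newcommand\V{\mathcal{V}}
\newcommand\area{\operatorname{area}}
\newcommand\dist{\operatorname{dist}}
\newcommand\head[1]{\bigskip\noindent{\bf #1}}

\begin{document}

\title{Cusps on the boundary of the main hyperbolic component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_d$ be the hyperbolic component of $z^d$ in the space of complex
polynomials of degree $d$. We show, for every $d$, that the geometrically finite
polynomials with a parabolic cycle are dense in the boundary of $H_d$. This proves a conjecture of McMullen, the counterpart of his theorem
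that cusps are dense in the boundary of a Bers slice.
\end{abstract}

\maketitle

\section{Introduction}

For each $d\geq 2$, let $\Poly_d\simeq\C^{d-1}$ be the family of polynomials
$$g(z)=\lambda z+a_2z^2+\cdots+a_{d-1}z^{d-1}+z^d,$$
and let $H_d$ be the component of the set of hyperbolic polynomials which
contains $z^d$. A polynomial lies in $H_d$ when $|\lambda|<1$ and all of its
critical points are in the immediate basin of $0$. Its Julia set is then a
Jordan curve, and inside this curve it is conjugate to a Blaschke product. The
closure $\overline H_d$ is compact. In the dictionary between rational maps and
Kleinian groups, $H_d$ corresponds to a Bers slice.

The purpose of this paper is to show that every polynomial in $\del H_d$ can be
approximated, within $\del H_d$, by polynomials of the simplest kind.

\head{Cusps.}
A polynomial is a {\bf cusp} if it has a parabolic cycle. It is {\bf
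geometrically finite} if every critical point in its Julia set has a finite
orbit. McMullen proved that cusps are dense in the boundary of a Bers slice
\cite{Mc2} and conjectured the analogous statement for $\del H_d$
\cite{Mc1},\cite{Mc3}. The conjecture can be posed for cusps or for geometrically
finite maps (compare \cite[\S1.1]{DL}). We prove both forms at once.

\begin{theorem}\label{main}
For every $d\geq 2$, the polynomials in $\del H_d$ which have a parabolic cycle
and no critical point in the Julia set are dense in $\del H_d$.
\end{theorem}

\noindent
The choice of normal form does not matter. Conjugation by a translation gives a
finite map from $\Poly_d$ to the space of monic centered polynomials, and it
carries $\del H_d$ onto the boundary of the main hyperbolic component there.

Call $g\in\del H_d$ {\bf tame} if $|\lambda|<1$. On the way to Theorem
\ref{main}, we show that at a typical tame point only one critical point has left
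the basin. Critical points are always finite and counted with multiplicity.

\begin{theorem}\label{one}
Let $d\geq 3$. The polynomials with exactly $d-2$ critical points attracted to
$0$ form an open and dense subset of the tame part of $\del H_d$.
\end{theorem}

\head{Earlier work.}
For $d=2$, the boundary is the circle $|\lambda|=1$, and Theorem \ref{main} is
the density of the roots of unity. Roesch described the boundary in the
one-parameter families with a fixed critical point of maximal order \cite{Ro}.
Luo classified the geometrically finite polynomials in $\del H_d$ \cite{Lu}, and
Gao and Zeng characterized the subhyperbolic polynomials in the closures of
bounded hyperbolic components \cite{GZ}. These classifications do not say where
such maps accumulate.

The strongest earlier results known to me are those of Cao, Wang and Yin. They
prove local connectivity and rigidity on the tame part of $\del H_d$ \cite{CWY1},
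and they show that cusps are dense in a subset of $\del H_d$ of full Hausdorff
dimension \cite{CWY2}. Theorem \ref{main} covers the whole boundary.

\head{Holes and their iterates.}
Our argument has a parallel in work of DeMarco \cite{De}. She views a degenerate
rational map as a map of lower degree with finitely many holes, and she follows
the holes under iteration, keeping count with the measure of maximal entropy. In
degree 2, iteration extends to the boundary of moduli space except where the hole
is periodic. At those points the rescaled iterates converge to maps with a
parabolic fixed point, as in the examples of Epstein \cite{Ep}.

We use a similar dichotomy to produce parabolic cycles. At a tame point of $\del H_d$,
the Blaschke product drops in degree, and its holes appear in the dynamical plane
as limbs containing critical points. A periodic hole forces a cusp. We show that,
in the absence of cusps, a hole cannot move along a connected piece of the
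boundary. On the other hand, the measure of maximal entropy of a horseshoe selects
short paths from $H_d$ to boundary points where the hole must move. No theorem
of \cite{De} is needed for this.

The proof relies on three substantial results, each stated where it is used: the
limb decomposition of Roesch and Yin, the theorem of Kozlovski and van Strien on
line fields for box mappings, and the dimension formula of McMullen and Sullivan.

\head{Outline of the paper.}
Section \ref{limbs} contains the notation and the basic facts about rays and
holes. In Section \ref{linefields} we rule out invariant line fields for the
boundary maps that we need. The short paths are constructed in Section
\ref{paths}. They give complex hypersurfaces in $\del H_d$, and Theorem \ref{one}
follows in Section \ref{hypersurfaces}. Theorem \ref{main} is proved in Section
\ref{cusps}, and Section \ref{final} has some closing remarks. From now on,
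$d\geq3$.

\section{$\overline H_d$ and the holes at the boundary}\label{limbs}

In this section we record what a polynomial in $\overline H_d$ inherits from its
neighbors in $H_d$. We write $K(g)$ and $J(g)$ for the filled Julia set and the
Julia set. Both are connected for $g\in\overline H_d$. When $|\lambda|<1$, the
immediate basin of $0$ is denoted $A_g$.

\head{External rays.}
We use the following standard facts for connected Julia sets
\cite[\S18]{Mi},\cite{DH1}. Every periodic ray lands at a repelling or parabolic
periodic point. Every such point receives finitely many rays, and at least one;
they are periodic and have a common period. If a periodic ray lands at a
repelling point, then for nearby polynomials it lands at the continuation of that
point, and the closed ray varies continuously.

\begin{lemma}\label{rays}
Let $g\in\overline H_d$.
\begin{itemize}
\item[(i)] Each repelling periodic point is the landing point of exactly one ray.
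\item[(ii)] Each periodic point other than $0$ is repelling or has multiplier $1$.
\end{itemize}
\end{lemma}

\proof
Two rays landing at a repelling periodic point would also land together for
nearby maps in $H_d$, whose Julia sets are Jordan curves. This proves (i).

A point $y\neq0$ of period $p$ and multiplier $\rho\neq1$ persists under
perturbation. For nearby maps in $H_d$ it is repelling, and its ray is fixed by
the $p$-th iterate. The Yoccoz inequality \cite{Hu} places a logarithm of its
multiplier in the closed disk with center and radius $p\log d$. The same is then
true of $\rho$. This disk meets the imaginary axis only at $0$, so $|\rho|>1$.
\qed

\head{Limbs.}
The next result holds for any polynomial $g$ with connected Julia set.

\begin{theorem}\label{RY}\cite{RY}
Let $U$ be a bounded Fatou component which is fixed by $g$ and is an attracting
or parabolic basin. Then $U$ is a Jordan domain, and
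$$K(g)=\overline U\cup\bigcup_{x\in\del U}L_x,$$
where the {\bf limbs} $L_x$ are disjoint connected compact sets with
$L_x\cap\overline U=\{x\}$. Moreover:
\begin{itemize}
\item[(i)] If $L_x=\{x\}$, then exactly one ray lands at $x$. Otherwise, two rays
land at $x$ and separate $L_x-\{x\}$ from $U$.
\item[(ii)] $L_x\neq\{x\}$ if and only if $L_{g^n(x)}$ contains a critical point
for some $n\geq0$.
\end{itemize}
\end{theorem}

\noindent
A limb is {\bf trivial} if $L_x=\{x\}$. For tame $g$, we take $U=A_g$, and we call
$x\in\del A_g$ a {\bf hole} if $L_x$ contains a critical point. On $\del A_g$ the
map $g$ is conjugate to an expanding Blaschke product. In particular, periodic
points are dense in $\del A_g$, and so are the iterated preimages of any point.

\begin{lemma}\label{holes}
Suppose $g\in\del H_d$ is tame and is not a cusp. Then no hole is periodic. If
$L_x$ is nontrivial, then $g^n(x)$ is a critical point for some $n\geq0$. At
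least one critical point lies on $\del A_g$.
\end{lemma}

\proof
All periodic points on $\del A_g$ are repelling, so their limbs are trivial by
Lemma \ref{rays} and Theorem \ref{RY}(i). Hence no hole is periodic.

Suppose $L_x$ is nontrivial and the orbit of $x$ contains no critical point. Then
at least two rays land at each point of this orbit, so all of their limbs are
nontrivial. By Theorem \ref{RY}(ii), the orbit passes through a hole infinitely
often. There are finitely many holes, so one of them is periodic, a contradiction.

Finally, if every limb were trivial, then $A_g$ would be completely invariant. It
would contain all $d-1$ critical points, and $g$ would be in $H_d$.
\qed

\section{Invariant line fields}\label{linefields}

In this section we prove the following statement.

\begin{prop}\label{nilf}
Let $g\in\del H_d$. Suppose that $0$ is attracting or parabolic and that every
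other cycle in $\C$ is repelling. Then $J(g)$ carries no invariant line field.
\end{prop}

\noindent
The attracting case is close to the rigidity theorem of \cite{CWY1}. We need the
parabolic case as well, and we treat the two together. The method is the usual
one: a puzzle, of the kind used in \cite{RY}, induces a box mapping.

\head{Box mappings.}
A holomorphic map $R:\U\to\V$ between open sets $\U\subset\V$ is a {\bf complex
box mapping} if
\begin{itemize}
\item $R$ has finitely many critical points;
\item $\V$ is a finite union of Jordan domains with disjoint closures;
\item $R$ maps each component of $\U$ properly onto a component of $\V$; and
\item each component $V$ of $\V$ either is a component of $\U$, or meets $\U$ in a
union of Jordan domains with disjoint closures, each compactly contained in $V$.
\end{itemize}
The components of $R^{-n}(\V)$ are its pieces of depth $n$, and $K(R)$ is the set
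of points which can be iterated forever. The map is non-renormalizable if there
is no critical point $c\in K(R)$ and $k\geq1$ such that $R^k(c)$ lies in every
piece containing $c$.

\begin{theorem}\label{box}\cite{KvS},\cite[Thm 6.1]{CDKvS}
Let $R$ be a non-renormalizable complex box mapping. Suppose that
\begin{itemize}
\item[(i)] each component of $\U$ has a forward image not contained in $\U$;
\item[(ii)] for each $\ell$, the points of $K(R)$ whose orbits avoid the critical
pieces of depth $\ell$ form a set of area zero; and
\item[(iii)] for each orbit in $K(R)$ there is $\delta>0$ such that the orbit
passes infinitely often through components $W$ of $\U$ with
$\operatorname{mod}(V-\overline W)\geq\delta$, where $V$ is the component of $\V$
containing $W$.
\end{itemize}
Then $K(R)$ carries no invariant line field.
\end{theorem}

A point $x$ in the Julia set of a polynomial $G$ is {\bf conical} if, for some
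$r>0$ and infinitely many $n$, the pullback of the disk $B(G^n(x),r)$ to $x$ has
degree bounded independently of $n$. A conical point is not a Lebesgue density
point of the Julia set, since the pullbacks bring a definite proportion of the
Fatou set to arbitrarily small scales (see \cite{Ha}). So the conical points have
area zero.

\head{The puzzle.}
Suppose first that $0$ is attracting. Put $G=g$, $m=1$ and $U_1=A_g$, and work in
a disk coordinate on $U_1$ centered at $0$. Let $y_0\in\del U_1$ be a fixed point
of the Blaschke product, and let $y_0'\neq y_0$ be a preimage of $y_0$ on the
circle. Linearization at $y_0$ gives an invariant arc orthogonal to the circle,
and this arc has a lift ending at $y_0'$. Let $D_1=\{|z|<r\}$ with $r$ near $1$.
Let $X$ be the union of $\overline D_1$ and the two arcs, cut off where they reach
$\del D_1$. By the Schwarz lemma, $G(X)\subset X$.

Suppose next that $0$ is parabolic. Let $G$ be the first iterate of $g$ with
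$G'(0)=1$, let $U_1,\dots,U_m$ be the immediate basins, and put $y_0=0$. Choose an
invariant Jordan petal in each $U_i$ which absorbs all orbits in $U_i$ and whose
closure meets the Julia set only at $0$. Let $D_i$ be the component of its $k$-th
preimage which contains it. For large $k$, the closure of $D_i$ contains at least
two iterated preimages of $0$. Put $X=\bigcup\overline D_i$.

Here and below we use the fact that every component of the preimage of a bounded
Jordan domain under a polynomial is a Jordan domain, by the maximum principle.

In both cases $Y=X\cap J(G)$ is a finite forward invariant set of iterated
preimages of $y_0$. Let $\Gamma$ be the union of $X$, the rays landing on $Y$, and
the set where the escape rate is at least $1$. Then $G(\Gamma)\subset\Gamma$.
The set $\Gamma\cup\{\infty\}$ is a locally connected continuum without cut
points, so its complementary components are Jordan domains.

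The components of $\C-G^{-n}(\Gamma)$ are the {\bf pieces} of depth $n$. They are
Jordan domains, finite in number at each depth, and any two are nested or
disjoint. Every Fatou point lies in the interior of $G^{-n}(\Gamma)$ for large
$n$. A point $x\in J(G)$ is {\bf regular} if its orbit misses $Y$. It then lies in
a piece $P_n(x)$ of each depth $n$.

\begin{lemma}\label{vertex}
Let $P_0\supset P_1\supset\cdots$ be pieces of depths $0,1,\dots$ whose closures
all contain a point $y\in Y$. Then $\bigcap\overline P_n=\{y\}$.
\end{lemma}

\proof
The intersection $N$ is a continuum in $J(G)$. Since $G$ is finite-to-one, we may
apply an iterate and assume $y=y_0$.

We claim that the rays landing at $y_0$ cut the plane into $m$ sectors, each
containing one $U_i$. In the attracting case this is Lemma \ref{rays}(i). In the
parabolic case, $0$ is a fixed point of multiplicity $m+1$. The other
$\deg G-m-1$ fixed points are repelling, and each receives exactly one of the
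$\deg G-1$ fixed rays. So exactly $m$ rays land at $0$. They separate the $U_i$
from one another by Theorem \ref{RY}(i), which proves the claim.

Let $U$ be the basin in the sector containing $P_0$, and consider its limbs. Given
$x\in\del U-\{y_0\}$, choose iterated preimages $y_1,y_2$ of $y_0$ which separate
$x$ from $y_0$ in $\del U$. For large $n$, the set $G^{-n}(\Gamma)$ contains a
crosscut of $U$ from $y_1$ to $y_2$ and rays landing at these points. This curve
separates $y_0$ from $L_x$, so $N\cap L_x=\emptyset$. Thus $N\subset L_{y_0}$. The
closed sector containing $U$ meets $L_{y_0}$ only in $y_0$.
\qed

\bigskip
An orbit in $J(G)$ which stays close to $y_0$ must be fixed. Hence there is
$\eps>0$ such that every regular orbit passes infinitely often through
$$J_\eps=\{z\in J(G):\dist(z,Y)\geq\eps\}.$$
There is also an $M$ such that no piece of depth $M$ has a closure meeting both
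$J_\eps$ and $\Gamma$. Otherwise K\"onig's lemma would give a nest contradicting
Lemma \ref{vertex}. Pulling back, we find that for every regular $x$,
\begin{equation}\label{inside}
\overline{P_{n+M}(x)}\subset P_n(x)\quad\text{for infinitely many } n.
\end{equation}

\begin{lemma}\label{nonren}
If $c$ is a regular critical point of $G$ and $k\geq1$, then $G^k(c)\notin P_n(c)$
for all large $n$.
\end{lemma}

\proof
If not, $G^k$ maps $P_{n+k}(c)$ onto $P_n(c)$ for every $n$. We may replace $k$ by
a multiple which is at least $M$. The degree of this map equals a constant
$e\geq2$ for large $n$. By (\ref{inside}), it is polynomial-like for some large
$n$, with connected filled Julia set $N=\bigcap P_n(c)$. Its $e$ fixed points
differ from $0$, so they are repelling and distinct.

By Lemma \ref{rays}(i), each of them is the landing point of a ray fixed by $G^k$.
These rays avoid $N$. After straightening \cite{DH2}, their tails become invariant
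curves outside the filled Julia set of a polynomial of degree $e$. By Lindel\"of's
theorem, each of the $e$ fixed points of that polynomial receives a fixed ray. But
there are only $e-1$ fixed rays.
\qed

\head{Proof of Proposition \ref{nilf}.}
The critical points of $G$ which are not regular lie in $G^{-j}(\Gamma)$ for some
$j$, and so do their orbits. Suppose a regular orbit eventually avoids $P_n(c)$
for all regular critical points $c$ and some $n$. Then the maps
$G^k:P_k(x)\to P_0(G^k(x))$ along it have bounded degree. Its visits to $J_\eps$
show that $x$ is conical. So for almost every $x\in J(G)$ there is a regular
critical point $c_0$ such that the orbit of $x$ enters each $P_n(c_0)$ infinitely
often.

Fix a regular critical point $c_0$. By (\ref{inside}) and Lemma \ref{nonren}, we
can choose a large $n$ so that $V'=P_n(c_0)$ and $V=P_{n+M}(c_0)$ satisfy:
\begin{itemize}
\item[(a)] $\overline V\subset V'$, and $G^k(c_0)\notin V'$ for $1\leq k\leq M$;
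\item[(b)] if a critical point $c$ has $G^k(c)\in\overline{V'}$ for some $k\geq1$,
then $c$ is regular and $G^{k_c}(c)\in V$ for some least $k_c\geq1$.
\end{itemize}
If $k\geq1$ is the first time that $G^k(z)\in V$, call the piece $L$ of depth
$n+M+k$ containing $z$ a {\bf landing domain}. Distinct landing domains are
disjoint, and each is inside $V$ or disjoint from it. Let $L'\supset\overline L$
be the piece of depth $n+k$ containing $L$. We check three properties.

First, if $L'$ meets $V$, then $L'\subset V$. Otherwise $k<M$ and $c_0\in L'$,
contrary to (a). In particular, a landing domain outside $V$ has closure disjoint
from $\overline V$.

Second, the degree of $G^k:L'\to V'$ is bounded independently of $L$. Suppose
$G^i(L')$ contains a critical point $c$, with $0\leq i<k$. Then $k_c$ is defined,
by (b). If $k-i>k_c+M$, then $G^i(L')\subset P_{n+M+k_c}(c)$, so $L$ enters $V$ at
time $i+k_c<k$. This is impossible, so only boundedly many $i$ occur.

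Third, distinct landing domains $L_1,L_2$ have disjoint closures. Let their
landing times be $k_1\leq k_2$, and suppose the closures share a point. If
$k_1<k_2$, then $G^{k_1}(L_2)$ is a landing domain outside $V$ whose closure meets
$\overline V$, which we have excluded. If $k_1=k_2$, the common point is critical
for $G^{k_1}$. Then a critical orbit meets $\del V$, contrary to (b).

Let $\V$ be the union of $V$ and the landing domains outside $V$ which contain
critical points. Let $R:\U\to\V$ be the first return map of $G$ to $\V$. The
components of $\U$ are the landing domains contained in $\V$, and the critical
points of $R$ are critical points of $G$. By the three properties, $R$ is a
complex box mapping. It is non-renormalizable by Lemma \ref{nonren}.

Condition (i) of Theorem \ref{box} holds because every component of $\U$
eventually maps onto $V$. Every orbit in $K(R)$ visits $V$ infinitely often. Each
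landing domain $L\subset V$ has $L'\subset V$, and the modulus of
$L'-\overline L$ is bounded below by the second property. This gives (iii).

For (ii), let the orbit of $x\in K(R)$ avoid the critical pieces of $R$ of depth
$\ell$. Then $R^k$ has bounded degree on the piece of $R$ of depth $k$ containing
$x$. Whenever $R^k(x)$ lies in a landing domain $L\subset V$, we continue with the
map $L'\to V'$. This also has bounded degree, and it sends $R^k(x)$ into
$V\Subset V'$. So $x$ is conical, and (ii) holds.

Thus $K(R)$ carries no invariant line field. Almost every point of $J(g)$ is
eventually mapped into $K(R)$ for one of the finitely many choices of $c_0$. So
$J(g)$ carries none either.
\qed

\section{Short paths to the boundary}\label{paths}

In this section we find boundary points, near a given tame one, at which a
critical orbit falls on a horseshoe. A single prescribed path in the basin may
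lift to a long path in parameter space. We use a whole tree of paths instead, and
most of its branches have short lifts. This is a length-area argument in the
manner of Beurling and Poletsky, applied to a coding tree as in \cite{Pr}.

Call a tame $f\in\del H_d$ {\bf extremal} if no nearby point of $\del H_d$ has
more critical points attracted to $0$. Extremal polynomials are dense in the tame
part of $\del H_d$. Fix one of them, $f$.

To label the critical points, we pass to the family defined by $g(0)=0$ and
$g'(z)=d\prod(z-c_i)$, with $(c_1,\dots,c_{d-1})\in\C^{d-1}$. The projection to
$\Poly_d$ is finite and open, and we keep the names $H_d$ and $\del H_d$ for the
preimages. Since $f$ is not hyperbolic, some labeled critical point $c$ is not
attracted to $0$. Attraction is an open condition. So on any sufficiently small
ball $B$ centered at $f$, we have $|\lambda|<1$ and
\begin{equation}\label{star}
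c(g)\text{ is not attracted to $0$ for any } g\in\del H_d\cap B.
\end{equation}
Write $F_n(g)=g^n(c(g))$.

\head{The horseshoe.}
By a {\bf band} we mean the family of images of the circles $|\zeta|=r$, for
$r_0\leq r\leq r_1$, under a conformal map defined near this closed annulus.

\begin{lemma}\label{horseshoe}
There are an integer $m$, a Jordan domain $D$, a closed disk $Q\subset D$, a disk
$\Delta$ about $0$ disjoint from $D$, and two bands $\mathcal B$, $\mathcal B^*$
with the following properties, for all $g$ in a small enough ball $B$.
\begin{itemize}
\item[(i)] The map $g^m$ has two inverse branches $\psi_0^g,\psi_1^g$, defined
near $\overline D$ and holomorphic in $g$. They map $\overline D$ to disjoint
subsets of $D$.
\item[(ii)] Each curve of either band bounds a closed disk contained in $A_g$, and
$g(\Delta)\subset\Delta\subset A_g$.
\item[(iii)] Each curve of $\mathcal B$ lies in $D$, surrounds $Q$, and contains
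points $p_0,p_1$, independent of $g$, with $p_i\in\psi_i^g(Q)$.
\item[(iv)] Each curve of $\mathcal B^*$ surrounds $\overline\Delta$ and meets
both $Q$ and $\C-D$.
\end{itemize}
\end{lemma}

\proof
It suffices to construct these objects for $f$, using the interior of $Q$ in (iii)
and (iv), since the conditions are then open.

Choose a repelling periodic point $y\in\del A_f$, of period $p$, which is not on a
critical orbit. Let $\chi$ be the contracting inverse branch of $f^p$ on a small
linearizing disk about $y$. Choose $y'\neq y$ in this disk, with
$y'\in\del A_f$ and $f^{kp}(y')=y$. Let $\eta$ be the inverse branch of $f^{kp}$
taking $y$ to $y'$. Since $f:\overline A_f\to\overline A_f$ is a branched cover of
closed disks, both branches map points of $A_f$ near $y$ into $A_f$.

Let $D$ be a much smaller disk about $y$. As $A_f$ is a Jordan domain, one
component $A'$ of $A_f\cap D$ contains all points of $A_f$ close to $y$. Fix
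$b\in A'$, and put $\psi_0=\chi^{j+k}$ and $\psi_1=\chi^j\circ\eta$. For large
$j$, (i) holds, and $b,\psi_0(b),\psi_1(b)$ are distinct points of $A'$.

Let $Q$ be a small disk about $b$. Take an analytic Jordan curve in $A'$ which
surrounds $Q$ and passes through $\psi_0(b)$ and $\psi_1(b)$. Take another in $A_f$
which surrounds $0$ and passes through $b$ and a point outside $\overline D$.
Thicken them slightly to bands, and choose $\Delta$ small.
\qed

\bigskip
For a word $w=w_1\cdots w_k$ in $\{0,1\}$, put
$\psi_w^g=\psi^g_{w_1}\circ\cdots\circ\psi^g_{w_k}$. For an infinite word
$\omega$, let $\omega|k$ be its first $k$ letters. The disks
$\psi^g_{\omega|k}(D)$ shrink, uniformly on a slightly smaller ball $B$, to a point
$x_\omega(g)\in J(g)$. This point is holomorphic in $g$, and its orbit contains no
critical point. Distinct words give distinct points.

If $Q_1$ is the closed disk bounded by a curve of $\mathcal B$, then consecutive
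disks $\psi^g_{\omega|k}(Q_1)$ intersect, by (iii). So they all lie in $A_g$, and
$x_\omega(g)\in\del A_g$.

\head{Lifting the tree.}
Choose $g_0\in H_d\cap B$, and let $T$ be the disk in which $B$ meets the complex
line through $g_0$ and $f$. Let $\Omega$ be the component of $H_d\cap T$ containing
$g_0$. Let $\sigma$ be the segment from $g_0$ toward $f$, stopped at its first
point $g_1\in\del H_d$.

\begin{lemma}\label{lengtharea}
There is a constant $C$ with the following property. Let $F$ be holomorphic and
non-constant on $T$, and let $X\subset T$ be open. Then each band contains a curve
$\gamma$, free of critical values of $F$, such that every lift to $X$ of a path
going at most once around $\gamma$ has length at most $C\sqrt{\area(X)}$.
\end{lemma}

\proof
Let $\rho(z)$ be the supremum of $1/|F'(t)|$ over $t\in X\cap F^{-1}(z)$, or $0$ if
there is no such $t$. By change of variables, $\iint\rho^2\leq\area(X)$. Every lift
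in question has length at most $\int_\gamma\rho\,|dz|$. By the Cauchy--Schwarz
inequality, this is at most $C\sqrt{\area(X)}$ for a set of curves $\gamma$ of
positive measure. Only countably many curves contain critical values.
\qed

\begin{prop}\label{short}
There are an integer $n\geq1$ and uncountably many words $\omega$ with the
following property. There are parameters $t_k\in\Omega$, converging to some
$g_\omega\in T\cap\del\Omega$, and points $z_k$ on curves of $\mathcal B$, such that
$$F_n(t_k)=\psi^{t_k}_{\omega|k}(z_k).$$
The function $F_n-x_\omega$ vanishes at $g_\omega$ and does not vanish identically
on $T$.
\end{prop}

\proof
The sets $\Omega_n=\{t\in\Omega:F_n(t)\notin\overline\Delta\}$ have areas tending
to $0$, since each $t\in\Omega$ lies in only finitely many of them. Take $n$ so
large that $F_n(g_0)\in\Delta$. Then $F_n-x_\omega$ is nonzero at $g_0$. Also, $F_N$
is non-constant on $T$ for all $N\geq n$, because $F_N(g_1)\notin\Delta$ by
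(\ref{star}).

For each finite word $w$, including the empty one, let
$$X_w=\{t\in\Omega:F_n(t)\in\psi^t_w(D)\}.$$
For words of a given length, these are disjoint open subsets of $\Omega_n$. Apply
Lemma \ref{lengtharea} to $F_{n+m|w|}$ and $X_w$, obtaining a curve
$\gamma_w\in\mathcal B$ and the bound $\ell_w=C\sqrt{\area(X_w)}$. Apply it to $F_n$
and $\Omega_n$, obtaining $\gamma^*\in\mathcal B^*$ and the bound
$\ell^*=C\sqrt{\area(\Omega_n)}$.

Give the infinite words the measure of maximal entropy, which assigns mass
$2^{-k}$ to each cylinder of length $k$. By the Cauchy--Schwarz inequality,
$$\int\sum_{k\geq0}\ell_{\omega|k}\,d\omega
=\sum_{k\geq0}2^{-k}\sum_{|w|=k}\ell_w
\leq C\sqrt{\area(\Omega_n)}\,\sum_{k\geq0}2^{-k/2}.$$
So for large $n$, a set of words of positive measure satisfies
\begin{equation}\label{budget}
\ell^*+\sum_{k\geq0}\ell_{\omega|k}<\dist(\sigma,\del T).
\end{equation}
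Fix such an $n$ and $\omega$.

The path $F_n(\sigma)$ starts inside $\gamma^*$. It ends outside, by (\ref{star})
and Lemma \ref{horseshoe}(ii). So $F_n(t)\in\gamma^*$ for some
$t\in\sigma\cap\Omega$. Starting there, lift one turn around $\gamma^*$ by $F_n$.
Along the lift, $c$ is attracted to $0$, so by (\ref{star}) the lift cannot meet
$\del H_d$. It therefore stays in $\Omega_n$ as long as it stays in $T$. Its length
is at most $\ell^*$, so by (\ref{budget}) the whole turn can be lifted. Since
$\gamma^*$ meets both $Q$ and $\C-D$, the lift contains a point $t_0$ with
$F_n(t_0)\in\gamma_\emptyset$.

Suppose that $w=\omega|k$, that $N=n+mk$, and that we have found $t_k\in X_w$ with
$F_N(t_k)\in\gamma_w$. Lift one turn around $\gamma_w$ by $F_N$, starting at $t_k$.
As before, the lift stays in $\Omega$ as long as it stays in $T$. It also stays in
$X_w$, because $F_N$ does not reach $\del D$. Its length is at most $\ell_w$, so by
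(\ref{budget}) the whole turn can be lifted.

Let $i$ be the next letter of $\omega$. At one point of the lift $F_N=p_i$, and
there $F_{N+m}\in Q$. At another point $F_N=p_{1-i}$. Going from the first toward
the second, $F_N(t)$ leaves $\psi^t_i(D)$, and at that moment
$F_{N+m}(t)\in\del D$. Before then, $F_{N+m}$ crosses $\gamma_{wi}$. This gives
$t_{k+1}\in X_{wi}$ with $F_{N+m}(t_{k+1})\in\gamma_{wi}$ and
$|t_{k+1}-t_k|\leq\ell_w$.

By (\ref{budget}), the $t_k$ converge to some $g_\omega\in T$. In the limit,
$F_n(g_\omega)=x_\omega(g_\omega)$ lies in the Julia set, so $g_\omega\notin H_d$.
\qed

\section{Hypersurfaces in $\del H_d$}\label{hypersurfaces}

In this section we show that a complex hypersurface in $\del H_d$ forces critical
points into the Fatou set. We then construct such a hypersurface near every
extremal polynomial.

\head{Counting deformations.}
We use two results of McMullen and Sullivan \cite[Thms 6.8, 7.1]{MS}. First, in
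any holomorphic family of rational maps, there is an open dense set of parameters
near which all maps are quasiconformally conjugate. Second, the quasiconformal
conjugacy class of a rational map is the image, in moduli space, of a holomorphic
map from a connected complex manifold of dimension
$$n_{AC}+n_{HR}+n_{LF}-n_P.$$
Here $n_{AC}$ counts the foliated equivalence classes of critical points in the
Fatou set with infinite orbit. The other terms count Herman rings, ergodic
invariant line fields on the Julia set, and parabolic cycles.

\begin{lemma}\label{count}
Let $Z\subset\del H_d$ be a complex manifold of dimension $d-2$. Suppose that, for
a dense set of $g\in Z$, every cycle in $\C$ other than $0$ is repelling.
\begin{itemize}
\item[(i)] If $|\lambda|<1$ on $Z$, then some $g\in Z$ has at least $d-2$ critical
points attracted to $0$.
\item[(ii)] If $\lambda$ is a constant root of unity on $Z$, then some $g\in Z$ has
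no critical point in its Julia set.
\end{itemize}
\end{lemma}

\proof
Choose $g$ in the given dense set such that all nearby maps in $Z$ are
quasiconformally conjugate to $g$. The map from $Z$ to moduli space is
finite-to-one, so the dimension above is at least $d-2$. A polynomial has no Herman
rings, and $n_{LF}=0$ by Proposition \ref{nilf}. The critical point at infinity is
fixed and does not contribute. So at least $d-2+n_P$ finite critical points lie in
the Fatou set, where they are attracted to $0$. We have $n_P=0$ in case (i) and
$n_P=1$ in case (ii).
\qed

\begin{lemma}\label{leaf}
For each word $\omega$ given by Proposition \ref{short}, there is a connected
complex manifold $Z_\omega\subset\del H_d\cap B$ of dimension $d-2$ on which
$F_n=x_\omega$.
\end{lemma}

\proof
Put $e=F_n-x_\omega$ and $e_k(g)=F_n(g)-\psi^g_{\omega|k}(z_k)$. Then $e_k\to e$
uniformly on $B$, and $e_k(t_k)=0$. Wherever $e_k$ vanishes, $c$ is attracted to $0$.
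By (\ref{star}), the zero set of $e_k$ is disjoint from $\del H_d$.

Choose coordinates $(t,s)$ with $T=\{s=0\}$. Since $e$ is not identically zero on
$T$, there is a polydisk $W_1\times W_2\Subset B$ about $g_\omega$ such that $e$ has
no zeros on $\del W_1\times\overline W_2$. The same is true of $e_k$ for large $k$.
The zero set of $e_k$ in the polydisk is then a finite branched cover of $W_2$. Its
connected component through $t_k$ lies in $H_d$ and projects onto $W_2$.

Letting $k\to\infty$, we see that $\{e=0\}\cap\overline H_d$ has a point in the
polydisk over every $s\in W_2$. Over some small ball in $W_2$, the set $\{e=0\}$ is
a finite union of holomorphic graphs. Since $\overline H_d$ is closed, it contains
an open piece of one of them. On this piece $c$ lies in the Julia set, so the piece
is in $\del H_d$.
\qed

\head{Proof of Theorem \ref{one}.}
The condition is open, because no point of $\del H_d$ has $d-1$ critical points
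attracted to $0$. For density, it suffices to show that every extremal $f$ has
$d-2$ attracted critical points.

The cusps in $B$ are contained in countably many irreducible hypersurfaces of $B$.
If one of these contains $Z_\omega$, then $F_n=x_\omega$ on all of it. For each
hypersurface this happens for at most one $\omega$. So we can choose $\omega$ such
that none of them contains $Z_\omega$. By Baire's theorem and Lemma
\ref{rays}(ii), the manifold $Z_\omega$ satisfies the hypothesis of Lemma
\ref{count}(i). Thus some point of $\del H_d\cap B$ has $d-2$ attracted critical
points. The ball $B$ can be taken arbitrarily small and $f$ is extremal, so the same
holds for $f$.
\qed

\section{The density of cusps}\label{cusps}

In this section we prove Theorem \ref{main}. We keep the notation of Section
\ref{paths}, and put $\Sigma=\del H_d\cap B$. We now know that, for small $B$ and
every $g\in\Sigma$, all critical points other than $c$ are attracted to $0$.

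\head{Without cusps, angles are constant.}
Suppose $\Sigma$ contains no cusp. By Lemma \ref{holes}, $c(g)\in\del A_g$ for every
$g\in\Sigma$. Also, a point of $\del A_g$ whose orbit misses $c(g)$ has a trivial
limb, so it is the landing point of a unique ray.

\begin{lemma}\label{angle}
Suppose $\Sigma$ contains no cusp. Let $z(g)\in\del A_g$ depend continuously on
$g\in\Sigma$, and suppose that its orbit never contains $c(g)$. Then the angle
$\theta(g)$ of the ray landing at $z(g)$ is constant on every connected subset of
$\Sigma$.
\end{lemma}

\proof
We first show that $\theta$ is continuous at each $h\in\Sigma$. Choose periodic
points $y_-,y_+\in\del A_h$ close to $z(h)$, one on each side. They are repelling,
with rays of angles $\theta_-$ and $\theta_+$. Form a loop from a path in $A_h$
joining $y_-$ to $y_+$, the tails of the two rays, and the arc of an equipotential
over the interval $\Theta$ from $\theta_-$ to $\theta_+$ which contains $\theta(h)$.
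This loop winds once around $z(h)$.

As $y_\pm$ tend to $z(h)$ monotonically, the intervals $\Theta$ decrease. Any ray
with angle in all of them accumulates only on the limb at $z(h)$, which is
trivial. So the intervals shrink to $\{\theta(h)\}$.

We may choose the ends of the path in $A_h$ to be invariant under the contracting
inverse branches at $y_\pm$. The path then persists inside $A_g$ for $g$ near $h$,
and the whole loop moves continuously. It still winds once around $z(g)$. The ray
landing at $z(g)$ must cross the loop, and it can do so only on the equipotential.
Hence $\theta(g)\in\Theta$, and $\theta$ is continuous.

For any $g\in\Sigma$, the point $c(g)$ is a hole, so two rays land there and cut off
its limb. They bound an open interval of angles, none of whose rays lands on
$\del A_g-\{c(g)\}$. The orbit of $\theta(g)$ under multiplication by $d$ avoids
this interval, so it is not dense. The angles with dense orbit are dense in the
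circle. Therefore the image of $\theta$ contains no interval.
\qed

\begin{prop}\label{cuspexists}
The set $\Sigma$ contains a cusp.
\end{prop}

\proof
Suppose not, and take $n$, $\omega$ and $g_\omega$ from Proposition \ref{short}.

The domain $\Omega$ is simply connected. Indeed, on a Jordan curve in $\Omega$ the
critical orbits converge to $0$ uniformly. By the maximum principle they converge to
$0$ inside the curve, so the inside consists of hyperbolic maps and lies in
$\Omega$. Hence $\del\Omega$ is a continuum. It follows that $g_\omega$ belongs to a
continuum $S\subset T\cap\del\Omega\subset\Sigma$ with more than one point.

Both $F_n(g)$ and $x_\omega(g)$ satisfy the hypotheses of Lemma \ref{angle}. For
$F_n$, this is because $n\geq1$ and a critical point in the Julia set is not
periodic. The two points agree at $g_\omega$. So they are landing points of the same
ray for every $g\in S$. Thus $F_n-x_\omega$ vanishes on $S$, and hence on all of
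$T$. This contradicts Proposition \ref{short}.
\qed

\head{Proof of Theorem \ref{main}.}
Let $O\subset\Poly_d$ be an open set meeting $\del H_d$.

Suppose first that $O$ contains a tame point. Then it contains an extremal one, and
we may choose $B$ lying over $O$. Proposition \ref{cuspexists} gives a cusp
$g\in\Sigma$. Its parabolic cycle attracts a critical point, which must be $c(g)$.
All of the other critical points are attracted to $0$. So $J(g)$ contains no
critical point.

Suppose instead that $|\lambda|=1$ on $\del H_d\cap O$. Shrink $O$ to a polydisk
centered at a point of $\del H_d$. The set $O\cap\{|\lambda|<1\}$ is connected, meets
$H_d$, and misses $\del H_d$. So it is contained in $H_d$. For a suitable root of
unity $\zeta$, the slice $Z=O\cap\{\lambda=\zeta\}$ is therefore a nonempty manifold
of dimension $d-2$ in $\del H_d$.

Consider the affine space $\{\lambda=\zeta\}$. For each $p$, the maps with a nonzero
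point of period $p$ and multiplier $1$ form a constructible subset. For large $|a|$,
the polynomial $\zeta z+az^2+z^d$ has $d-2$ escaping critical points, and so do its
neighbors. The remaining critical point is attracted to $0$, so these maps have no
other parabolic cycle. Each of the constructible sets thus misses a nonempty open
set, and lies in a proper subvariety.

By Baire's theorem and Lemma \ref{rays}(ii), the manifold $Z$ satisfies the
hypothesis of Lemma \ref{count}(ii). We obtain $g\in\del H_d\cap O$ with a parabolic
fixed point at $0$ and no critical point in its Julia set.
\qed

\section{Final remarks}\label{final}

The two cases in the proof correspond to the two ways in which the Blaschke product
can degenerate. In the first, it retains degree at least 2, and a cusp is found by
moving a hole. In the second, it tends to a rotation, and the hole becomes periodic
when the rotation has finite order, just as on the boundary studied in \cite{De}. We
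have not decided whether $\del H_d$ can contain an open piece of the hypersurface
$\{|\lambda|=1\}$ when $d\geq3$. The proof does not require an answer.

The density of geometrically finite maps is also expected for other hyperbolic
components \cite[\S1.1]{DL}, and it is not proved here. Proposition \ref{short} uses
only condition (\ref{star}) and the horseshoe of Lemma \ref{horseshoe}, so it may be
useful in that setting. The special nature of $H_d$ enters through Lemma \ref{rays},
which excludes renormalization in Lemma \ref{nonren} and turns a periodic hole into
a cusp in Lemma \ref{holes}.

\begin{thebibliography}{CDKvS}

\bibitem[CWY1]{CWY1}
J.~Cao, X.~Wang, and Y.~Yin.
Boundary of the central hyperbolic component I: dynamical properties.
Preprint.

\bibitem[CWY2]{CWY2}
J.~Cao, X.~Wang, and Y.~Yin.
Boundary of the central hyperbolic component II: boundary extension theorem.
Preprint.

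\bibitem[CDKvS]{CDKvS}
T.~Clark, K.~Drach, O.~Kozlovski, and S.~van Strien.
The dynamics of complex box mappings.
{\em Arnold Math. J.} {\bf 8}(2022), 319--410.

\bibitem[De]{De}
L.~DeMarco.
The boundary of the moduli space of quadratic rational maps.
Preprint, 2004. Published as: The moduli space of quadratic rational maps.
{\em J. Amer. Math. Soc.} {\bf 20}(2007), 321--355.

\bibitem[DH1]{DH1}
A.~Douady and J.~H. Hubbard.
{\em \'Etude dynamique des polyn\^omes complexes}.
Publ. Math. d'Orsay, 1984--85.

\bibitem[DH2]{DH2}
A.~Douady and J.~H. Hubbard.
On the dynamics of polynomial-like mappings.
{\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 18}(1985), 287--343.

\bibitem[DL]{DL}
D.~Dudko and Y.~Luo.
Sierpinski carpet hyperbolic components of disjoint type are bounded.
arXiv:2509.25658.

\bibitem[Ep]{Ep}
A.~Epstein.
Bounded hyperbolic components of quadratic rational maps.
{\em Ergodic Theory Dynam. Systems} {\bf 20}(2000), 727--748.

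\bibitem[GZ]{GZ}
Y.~Gao and J.~Zeng.
Polynomials in molecules.
arXiv:2601.18605.

\bibitem[Ha]{Ha}
P.~Ha\"{\i}ssinsky.
Rigidity and expansion for rational maps.
{\em J. London Math. Soc.} {\bf 63}(2001), 128--140.

\bibitem[Hu]{Hu}
J.~H. Hubbard.
Local connectivity of Julia sets and bifurcation loci: three theorems of
J.-C.~Yoccoz.
In {\em Topological Methods in Modern Mathematics}, pages 467--511. Publish or
Perish, 1993.

\bibitem[KvS]{KvS}
O.~Kozlovski and S.~van Strien.
Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials.
{\em Proc. London Math. Soc.} {\bf 99}(2009), 275--296.

\bibitem[Lu]{Lu}
Y.~Luo.
On geometrically finite degenerations I: boundaries of main hyperbolic components.
arXiv:2101.07880.

\bibitem[Mc1]{Mc1}
C.~McMullen.
Geometrically finite maps and Kleinian groups.
Problem list, 1990.

\bibitem[Mc2]{Mc2}
C.~McMullen.
Cusps are dense.
{\em Ann. of Math.} {\bf 133}(1991), 217--247.

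\bibitem[Mc3]{Mc3}
C.~McMullen.
Rational maps and Teichm\"uller space: analogies and open problems.
In {\em Linear and Complex Analysis Problem Book 3}, Lecture Notes in Math. 1574.
Springer, 1994.

\bibitem[MS]{MS}
C.~McMullen and D.~Sullivan.
Quasiconformal homeomorphisms and dynamics III: the Teichm\"uller space of a
holomorphic dynamical system.
{\em Adv. Math.} {\bf 135}(1998), 351--395.

\bibitem[Mi]{Mi}
J.~Milnor.
{\em Dynamics in One Complex Variable}.
Princeton University Press, third edition, 2006.

\bibitem[Pr]{Pr}
F.~Przytycki.
Riemann map and holomorphic dynamics.
{\em Invent. Math.} {\bf 85}(1986), 439--455.

\bibitem[Ro]{Ro}
P.~Roesch.
Hyperbolic components of polynomials with a fixed critical point of maximal order.
{\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 40}(2007), 901--949.

\bibitem[RY]{RY}
P.~Roesch and Y.~Yin.
Bounded critical Fatou components are Jordan domains for polynomials.
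{\em Sci. China Math.} {\bf 65}(2022), 331--358.

\end{thebibliography}

\end{document}
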